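\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\OA}{\mathrm{OA}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\title{A Product Construction for Orthogonal Arrays\\ with an Arbitrary Number of Levels}
\author{Claude}
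\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
He, Lin and Sun combine two $s$-level orthogonal arrays with $m_1$ and $m_2$ columns into one with $(s-1)m_1m_2+m_1+m_2$ columns, provided that $s$ is a prime power. This article obtains the same number of columns per run for every $s$. Both the runs and the columns are multiplied by a constant that depends only on $s$. The constant can be one only if a projective plane of order $s$ exists. The result follows from a necessary and sufficient condition, a matrix inequality, for prescribed vectors to be assembled into a difference scheme after replication. Two applications are given. For every $s$, infinitely many arrays come within an additive constant of Rao's bound, although for some $s$ the bound is never attained. For any family of admissible factors, the supremum of the number of columns per replicate is the value of a semidefinite program.
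\end{abstract}

\section{Introduction}

Large orthogonal arrays are commonly built from small ones. When two designs are crossed, the interaction of two $s$-level factors has $(s-1)^2$ degrees of freedom, which is enough for $s-1$ further factors. He, Lin and Sun \cite[Theorem 3.1]{HLS} use all of them. From arrays $\OA(n_1,m_1,s,2)$ and $\OA(n_2,m_2,s,2)$ they construct an
\begin{equation}\label{eq:hls}
\OA\big(n_1n_2,\ (s-1)m_1m_2+m_1+m_2,\ s,\ 2\big).
\end{equation}
Their method multiplies levels in a Galois field, so $s$ has to be a prime power.

For other $s$, the classical methods waste degrees of freedom. Replacing the field by mutually orthogonal Latin squares replaces the coefficient $s-1$ by the number of squares, which is one when $s=6$. The difference scheme method \cite{BB,HSS} is free of waste only when the scheme is square. The square schemes reported in \cite{Kido,vGJ} are all over groups of prime power order, and \cite{Kido} records the conjecture that there are no others. Harvey and Sahami \cite{HS} treat every $s$ and every strength, with run sizes polynomial in Rao's bound. See \cite{LS} for a recent review.

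This article shows that \eqref{eq:hls} holds for every $s$ once the runs and the columns are both multiplied by a constant $h(s)$. The underlying result is more general. It says that a fractional design, in which candidate columns carry weights, can be turned into an exact difference scheme by replication, with no loss.

The proof borrows several ideas. Complementary families are substituted into orthogonal designs as in Seberry \cite{Seb} and Craigen \cite{Cra}. Signs are produced by quadratic Gauss sums as in Butson \cite{But} and de Launey and Dawson \cite{dLD}. We also use Kharaghani's rank-one blocks \cite{Kha}, Mukhopadhyay's recursion \cite{Muk}, and the path form of Golay sequences due to Davis and Jedwab \cite{DJ}. Lemma \ref{lem:spread} rests on a decomposition of a complete bipartite graph of the kind studied by H\"aggkvist \cite{Hag}.

Section 2 fixes notation. Section 3 gives the construction and the main results, Section 4 the applications, and Section 5 the limitations. All proofs are in the Appendix.

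\section{Definitions, Notation and Background}

An $\OA(n,m,s,2)$ is an $n\times m$ matrix on $s$ symbols in which every column is balanced and any two columns show all pairs of symbols equally often. We allow $m=1$. Rao's bound is $m\le(n-1)/(s-1)$, and an array attaining it is \emph{saturated} \cite{HSS}. The \emph{contrast space} of a balanced column consists of the functions of that column that have sum zero. Write $[n]=\{1,\dots,n\}$, and let $\one_n^\perp$ be the space of vectors in $\R^n$ with sum zero.

The levels are the elements of a multiplicative abelian group $G$ of order $s\ge2$. A \emph{$G$-matrix} has entries in $G\cup\{0\}$, and it is \emph{full} if no entry is zero. The letter $\chi$ always denotes a nontrivial character of $G$, applied entrywise with $\chi(0)=0$. We use the following convention.

\begin{quote}
An identity or inequality involving elements of $G$ is asserted after applying $\chi$, for every $\chi$. The matrices constructed never depend on $\chi$.
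\end{quote}

Thus $\sum_{g\in G}g=0$, and the adjoint $D^*$ of a $G$-matrix is obtained by transposing it and inverting its nonzero entries. A full matrix $D$ with $n$ rows is a \emph{difference scheme} if $D^*D=nI$. A square difference scheme is a \emph{generalized Hadamard matrix}. Balanced columns $d_1,\dots,d_m$ form an orthogonal array exactly when $\chi(d_i)\perp\chi'(d_j)$ for all $i\ne j$ and all $\chi,\chi'$. If the runs are indexed by $[h]\times Y$, the sets $\{k\}\times Y$ are called \emph{slices}.

\section{Design Construction and Main Results}

The construction uses two auxiliary difference schemes. The first is a generalized Hadamard matrix $H$ of order $h$. The second, $L$, has rows indexed by $[h]\times G$ and has $h(s-1)$ columns, each of which is a permutation of $G$ on every slice.

Let $A$ be an $\OA(n_1,m_1,s,2)$, and let each of $B_1,\dots,B_{n_1}$ be an $\OA(n_2,m_2,s,2)$. The runs of the new design are the triples $(k,i,j)\in[h]\times[n_1]\times[n_2]$. In such a run, let $a_p$ be the $(i,p)$ entry of $A$ and $b_q$ the $(j,q)$ entry of $B_i$. The columns are
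\begin{equation}\label{eq:design}
a_p\,L\big((k,b_q),c\big),\qquad a_p\,H(k,c'),\qquad b_q\,H(k,c'),
\end{equation}
for $p\in[m_1]$, $q\in[m_2]$, $c\in[h(s-1)]$ and $c'\in[h]$. When $G$ is the additive group of a field, one can take $h=1$ and let $L$ be the nonzero part of the multiplication table. This gives the design of \cite{HLS}. In general, $H$ and $L$ are supplied by the following criterion.

\begin{theorem}\label{thm:crit}
Let $u_1,\dots,u_k$ be $G$-valued vectors on a finite set $Y$, none a $G$-multiple of another, and let $w_1,\dots,w_k$ be positive rational numbers. The following are equivalent.
\begin{itemize}
\item[(i)] $\sum_i w_i\,u_iu_i^*\le |Y|\,I$ in the positive semidefinite order.
\item[(ii)] For some $h$ there is a difference scheme on $[h]\times Y$ with $h\sum_iw_i$ columns such that, on each slice and for each $i$, exactly $hw_i$ of the columns are $G$-multiples of $u_i$.
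\end{itemize}
For finitely many systems $(Y,u_i,w_i)$ satisfying (i), the same $h$ can be used.
\end{theorem}

\begin{theorem}\label{thm:main}
For every integer $s\ge2$ there is an integer $h=h(s)$ for which $H$ and $L$ exist. For all $A$ and $B_1,\dots,B_{n_1}$ as above, the columns \eqref{eq:design} form an
\[
\OA\big(hn_1n_2,\ h[(s-1)m_1m_2+m_1+m_2],\ s,\ 2\big),
\]
and every column is balanced on each of the $h$ slices.
\end{theorem}

\begin{remark}
The number of columns is the best possible. If the ingredients are saturated, the design has $n=hn_1n_2$ runs and $(n-h)/(s-1)$ columns. Together with the $h$-level factor that indexes the slices, they use all $n-1$ degrees of freedom.

Replication cannot be avoided either. With $h=1$ and $n_1=n_2=s$, the conclusion is an $\OA(s^2,s+1,s,2)$. This is equivalent to a projective plane of order $s$, and there is no such plane for $s=6,14,21,22$, among other orders \cite{HSS}.
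\end{remark}

\begin{example}
Take $s=6$ and two arrays $\OA(36,3,6,2)$. The Latin square version of \eqref{eq:hls} gives 15 columns on 1296 runs. Theorem \ref{thm:main} gives $51h$ columns on $1296h$ runs, the rate that a field of order six would give.
\end{example}

\section{Applications}

\subsection{Arrays within a constant of Rao's bound}

For a prime power $s$, repeated use of \eqref{eq:hls} gives infinitely many saturated arrays. For general $s$ there is an infinite series in which the number of unused degrees of freedom stays fixed.

\begin{theorem}\label{thm:rao}
For every $s\ge2$ there are integers $h\ge1$ and $Z\ge2$ such that an
\[
\OA\big(n,\ (n-h)/(s-1),\ s,\ 2\big)
\]
exists for $n=hZ^j$ and every $j\ge1$.
\end{theorem}

Some defect is necessary in general, by the following classical condition of Shrikhande \cite{Shr}. It rules out $s=6$, for example.

\begin{proposition}\label{prop:shr}
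If $s\equiv2\pmod4$ and a saturated $\OA(n,m,s,2)$ with $m\ge2$ exists, then $s$ is a sum of two squares.
\end{proposition}

\subsection{Arrays built from prescribed factors}

Let $\cF$ be any family of balanced $s$-level columns on a finite set $X$, with no group structure assumed. Let $\Pi_f$ be the orthogonal projection onto the contrast space of $f\in\cF$. An array on $[h]\times X$ is \emph{built from $\cF$} if each of its columns agrees on each slice with some member of $\cF$, up to a relabelling of levels.

\begin{corollary}\label{cor:sdp}
The supremum of $m/h$, over all arrays $\OA(h|X|,m,s,2)$ built from $\cF$, equals
\[
\max\Big\{\sum_{f\in\cF}w_f:\ w_f\ge0,\ \sum_{f\in\cF}w_f\Pi_f\le I\Big\}.
\]
\end{corollary}

\section{Conclusion and Discussion}

The prime power hypothesis in \eqref{eq:hls} affects the amount of replication that is needed, and has no effect on the number of columns per run. The value of $h(s)$ given by the proof is far too large for practical use, and its least value is not determined here. Nor do we determine the least defect in Theorem \ref{thm:rao}, or decide when the supremum in Corollary \ref{cor:sdp} is attained. The method concerns strength two only.

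\appendix
\section{Proofs}

A function $f$ on an abelian group is identified with the matrix $(f(x-y))$. Products are then convolutions, the identity is the point mass $\delta=\delta_0$, and the eigenvalues are the Fourier coefficients $\hat f$. An \emph{array} is a matrix of blocks, and its order is counted in blocks. A \emph{signed array} over a set of $G$-matrices has blocks $0$ or $\pm gB$, with $g\in G$ and $B$ in the set. It is \emph{unsigned} if no minus sign occurs.

Section \ref{ss:signed} solves the problem when signs and zeros are allowed. Section \ref{ss:signs} removes the signs. Sections \ref{ss:fam} and \ref{ss:gh} construct the generalized Hadamard matrices that remove the zeros. In Sections \ref{ss:signs}--\ref{ss:gh} we assume $s\ge3$.

\subsection{Signed arrays}\label{ss:signed}

Let $z_1,\dots,z_k$ be commuting normal matrices. The Jordan--Wigner array $\Lambda(z_1,\dots,z_k)$ has rows and columns indexed by the subsets of $[k]$. Its block at $(S,S\triangle\{i\})$ is $(-1)^{|S\cap[i-1]|}$ times $z_i$ if $i\notin S$, and the same sign times $z_i^*$ if $i\in S$. All other blocks are zero. The terms belonging to the different $i$ are Hermitian and anticommute, so
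\begin{equation}\label{eq:jw}
\Lambda^*=\Lambda,\qquad \Lambda^2=I\otimes\sum_i z_iz_i^*.
\end{equation}
When all $z_i=1$, we call these terms $\gamma_1,\dots,\gamma_k$. Tensoring a signed array with $\gamma_1+\dots+\gamma_k$ multiplies its Gram matrix by $k$. Put $E=\sm{0&1\\1&0}$.

\begin{lemma}\label{lem:full}
For each $T$ there is an array $\Gamma(z_1,\dots,z_T)$ of order $n=2^{2T+2}T$, in which every block is one of $\pm z_i,\pm z_i^*$, such that $\Gamma^*\Gamma=(n/T)\,I\otimes\sum z_iz_i^*$ for all commuting normal $z_i$. In particular, there is a real Hadamard matrix of order $n$.
\end{lemma}

\begin{proof}
Let $P$ be the cyclic shift on $\Z_{4T}$. Apply $\Lambda$ to the $2T$ matrices
\[
z_i\otimes(P^{2i-1}+P^{1-2i})\otimes I_2,\qquad z_i\otimes(P^{2i-1}-P^{1-2i})\otimes E .
\]
The square of the result is $4I\otimes\sum z_iz_i^*$. Only residues of opposite parity are joined, so the Gram matrix keeps this form if we retain the rows with even residue and the columns with odd residue. Each odd residue equals $\pm(2i-1)$ in exactly one way. Hence we get a $4T\times4T$ array of monomial matrices of order $2^{2T}$. Multiply each of them on the right by a Sylvester matrix.
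\end{proof}

\begin{lemma}\label{lem:spread}
Let $P$ be an $n\times n'$ array in which $e$ cells, including all the nonzero ones, are numbered by $\Z_e$. Let $H$ be a real or generalized Hadamard matrix whose order $h$ is divisible by $nn'e^{n'}$. Then there is an $(h^2e/n')\times(h^2e/n)$ array $R(I\otimes P)R'$ with the following properties.
\begin{itemize}
\item[(i)] Up to permutations, $R$ and $R'$ are direct sums of copies of $H$.
\item[(ii)] Each entry is the entry of a numbered cell of $P$, multiplied by two entries of $H$.
\item[(iii)] The number of that cell depends only on the position and on $n,n',e,h$. All numbers are equally frequent in each row and in each column.
\end{itemize}
\end{lemma}

\begin{proof}
Index the columns of $P$ by $\Z_{n'}$. Let $\kappa(u,v)$ be the number of the cell $(u,v)$, and put $\kappa(u,v)=0$ for an unnumbered cell. Take one copy of $P$ for each
\[
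(\beta,z,i,j)\in\Z_{n'}\times\Z_e^{n'}\times[h/(n'e^{n'-1})]\times[h/(nn')].
\]
Label its row $u$ by $(x,i)$, where $x_b=z_b+\kappa(u,b-\beta)$ for $b\in\Z_{n'}$. Label its column $v$ by $(v+\beta,z_{v+\beta},j)$. Each label is carried by exactly $h$ rows or $h$ columns.

The labels $(x,i)$ and $(b,y,j)$ meet in exactly one numbered cell of one copy. Indeed, its number must be $x_b-y$, and this determines $(u,v)$, then $\beta$, and then $z$. Now multiply each class of $h$ equally labelled rows, and each such class of columns, by $H$.
\end{proof}

Let $P$ have entries in a rational vector space. An array is \emph{derived} from $P$ if it has the form $R(I\otimes P)R'$, where $R$ and $R'$ are rational matrices that are nonzero real multiples of orthogonal matrices. This relation is transitive.

\begin{lemma}\label{lem:exchange}
Let $v_1,\dots,v_k$ be nonzero vectors, with repetitions allowed. Suppose that $\sum_iv_i\otimes v_i$ is a positive multiple of $\sum_{a,b}P_{ab}\otimes P_{ab}$. Then there is an array derived from $P$ whose nonzero entries are, up to sign, the members of the list $v_1,\dots,v_k$, each taken equally often.
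\end{lemma}

\begin{proof}
Let $\mathbb L$ be the $\Z[1/2]$-module generated by the $v_i$. The entries of $P$ have the same rational span as the $v_i$, so after scaling they lie in $\mathbb L$. A \emph{measure} is a finite nonnegative rational combination of symbols $[a]$, $a\in\mathbb L$, where $[a]=[-a]$ and $[0]=0$. It is \emph{realized} if it is proportional to the sum of the symbols of the entries of a derived array. We must realize $\nu=\sum_i[v_i]$.

\emph{Step 1: moves.} For rational $\epsilon>0$, a move replaces a part of a measure according to
\begin{equation}\label{eq:move}
\epsilon\big([a]+[b]\big)\ \longrightarrow\ \tfrac\epsilon2\big([a+b]+[a-b]\big).
\end{equation}
Moves preserve realizability. To see this, take a direct sum of many copies of the array, so that the part to be moved consists of $l$ entries $\pm a$ and $l$ entries $\pm b$, and most cells are zero. Number all the cells in two ways. Arrange that cells with equal numbers hold $(\pm a,\pm b)$ in $l$ cases and $(\pm b,\pm a)$ in $l$ cases, and that every other nonzero entry is paired with zero. Lemma \ref{lem:spread}, with a real $H$, gives two derived arrays $P_1,P_2$ in which entries at equal positions are paired in this way. The array
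\[
\begin{pmatrix}P_1+P_2&P_1-P_2\\P_1-P_2&P_1+P_2\end{pmatrix}
=\begin{pmatrix}I&I\\I&-I\end{pmatrix}
\begin{pmatrix}P_1&0\\0&P_2\end{pmatrix}
\begin{pmatrix}I&I\\I&-I\end{pmatrix}
\]
is derived and realizes the new measure.

With $a=b$, a move replaces $4\epsilon[a]$ by $\epsilon[2a]$. The opposite replacement is obtained by doubling all of the remaining measure in this way and then halving the array. Applying \eqref{eq:move} to $a+b$ and $a-b$ now shows that every move can be reversed.

Write $\sim$ for the equivalence relation generated by moves. It respects sums and positive rational multiples. Small moves add $a\pm b$ or $a/2$ to the support and remove nothing. So any finite subset of the module generated by the support can be brought into the support.

\emph{Step 2: the right module.} The entries of $P$ generate a module containing $d\mathbb L$, for some integer $d\ge1$. By Step 1 and multiplication by $d$, some derived array has all its entries in $d\mathbb L$ and has each $\pm d^2v_i$ as an entry. Take many copies of it.

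For each $i$, choose such an entry in a fresh copy. Apply the orthogonal matrix $\one\one^T/d-I$ of order $2d$ to its row together with $2d-1$ rows from other fresh copies. Do the same with its column, again using fresh copies. Only the chosen entry is affected twice. Hence all the new entries lie in $\mathbb L$, and $\pm v_i$ is among them.

We have realized a measure $\mu$ whose support generates $\mathbb L$. Derivation preserves the second moment up to a scalar, so we may scale $\mu$ to have the same second moment as $\nu$.

\emph{Step 3: $\mu\sim\nu$.} A rational function on $\mathbb L$ that satisfies the parallelogram law is a quadratic form. By duality, $\mu-\nu$ is a finite rational combination of differences between the two sides of \eqref{eq:move}.

Choose $\mu'\sim\mu$ whose support contains all the nonzero vectors in this combination. For large $N$ the moves can be carried out on $\mu+N\mu'$. This gives $\mu+N\mu\sim\nu+N\mu$, and likewise $\mu+N\nu\sim\nu+N\nu$. Now change the summands of $(2N+1)\mu$ into $\nu$, one at a time. This is possible because at least $N$ of the other $2N$ summands are always equal to one another.
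\end{proof}

\subsection{Removing signs}\label{ss:signs}

Fix an odd prime $\ell\equiv-1\pmod s$. Let $q=r^2$, where $r$ is an odd power of $\ell$. Define $\theta:\F_q\to G\cup\{0\}$ to vanish at $0$ and to be constant on each of the $r+1$ punctured $\F_r$-lines, taking each value in $G$ on equally many lines. A nontrivial additive character is trivial on exactly one line. Hence $\theta$ is even, $\hat\theta(0)=0$, and $|\hat\theta|^2=q$ elsewhere. The bordered matrix $C=\sm{0&\one^T\\ \one&\theta}$ satisfies $C^*C=qI$.

\medskip\noindent\emph{Twisting.}
Let $F$ be a field of odd order with quadratic character $\eta$. We use the following consequence of \cite[Theorem 3]{Wil}. For any sign matrix $(\epsilon_{uv})$, if $|F|$ is large in terms of its size, there are $\alpha_u,\beta_v\in F$ with $\eta(\alpha_u-\beta_v)=\epsilon_{uv}$.

Let $S=(\epsilon_{uv}B_{uv})$, where each $B_{uv}$ is a function on $F$ whose values are $G$-matrices. The \emph{twist} $\tilde S$ is the unsigned array of the functions
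\[
(x,y)\longmapsto B_{uv}\big(y-x^2/(\alpha_u-\beta_v)\big)
\]
on $F^2$. For a nontrivial additive character $\psi$ and $\tau,d\ne0$,
\begin{equation}\label{eq:gauss}
\sum_x\psi(\xi x+\tau x^2/d)=\mathfrak g\,\eta(\tau d)\,\psi\big(-\xi^2d/(4\tau)\big),
\end{equation}
where the constant $\mathfrak g$ has $|\mathfrak g|^2=|F|$. So the Fourier transform of $\tilde S$ at $(\xi,\tau)$ is
\begin{equation}\label{eq:twist}
\begin{cases}
|F|^{1/2}\,D\hat S(\tau)D',&\tau\ne0,\\
0,&\tau=0,\ \xi\ne0,\\
|F|\,\big(\hat B_{uv}(0)\big),&\tau=\xi=0.
\end{cases}
\end{equation}
Here $D$ and $D'$ multiply the block rows and block columns by scalars of modulus one, which do not depend on the $B_{uv}$.

Twisting can also be used to reverse one chosen sign and leave the others in place. This needs only two values of $\alpha_u$ and two of $\beta_v$, so it works whenever $|F|$ exceeds an absolute constant. In either form the signs are lost at $\tau=0$. The next lemma repairs this.

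\begin{lemma}\label{lem:pair}
There are square $G$-matrices $X_1,X_2$ and an integer $w>0$ such that
\[
X_1^*X_1=X_2^*X_2=wI,\qquad X_1^*X_2=-X_2^*X_1.
\]
\end{lemma}

\begin{proof}
Fix a large $q$ as above. Put $Y=\F_q^2$, $N=q^2$ and $\mu=q-1$. For twisting, regard $Y$ as a field. Call a function $Y\to G\cup\{0\}$ \emph{null} if its sum is zero. The \emph{energy} of a list $\cZ$ of functions at a frequency $\tau$ is $e(\cZ)=\sum_{Z\in\cZ}|\hat Z(\tau)|^2$.

\emph{Step 1.} The null function $y\mapsto\theta(a\cdot y)$ has energy $q^3$ on the punctured line $\F_qa$ and zero elsewhere. One such function for each line gives a list $\cD$ with energy $q^3$ at all $\tau\ne0$.

Let $F_+$ be the indicator of $\{(y,y):y\ne0\}$, and let $F_-=\theta\otimes\theta^*-F_+$. Both take values in $G\cup\{0\}$, and their sums are $\mu$ and $-\mu$. Put $z=\hat\theta(\tau_1)\overline{\hat\theta(\tau_2)}$. If $\tau_1+\tau_2\ne0$, then $(\hat F_+,\hat F_-)=(-1,z+1)$. At the other nonzero frequencies, $z=q$ and $(\hat F_+,\hat F_-)=(\mu,1)$. The list $\cZ_0$ of the null functions $\theta\otimes\delta+g\,\delta\otimes\theta$, for $g\ne1$, has energy
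\[
(s-1)\big(|\hat\theta(\tau_1)|^2+|\hat\theta(\tau_2)|^2\big)-z-\bar z .
\]
Thus $|\hat F_+|^2$ and $|\hat F_-|^2+e(\cZ_0)$ are constant on each punctured line. Their values are integers independent of $\chi$, and they are at most $N\mu^2$. Using copies of $\cZ_0$ and members of $\cD$, we get lists $\cZ_\pm$ of null functions with
\begin{equation}\label{eq:top}
q^3|\hat F_\pm|^2+e(\cZ_\pm)=q^3N\mu^2\qquad(\tau\ne0).
\end{equation}

\emph{Step 2.} Given two lists $\cZ,\cZ'$ of null functions, apply $\Lambda$ to their union and separate the terms belonging to the two lists. Remove the signs one at a time by a common sequence of twists, and tensor with copies of $C$. For every large integer $a$, this gives square $G$-matrices $V,V'$ that are convolutions in $y\in Y$, vanish at $\tau=0$, and satisfy
\[
V^*V=q^ae(\cZ)I,\qquad V'^*V'=q^ae(\cZ')I,\qquad V^*V'=-V'^*V
\]
at each frequency. If only one list is used, we can make $V$ Hermitian by passing to $\sm{0&V\\V^*&0}$. Fix one $a$ for all the uses below, and put $W=q^{a+3}$.

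\emph{Step 3.} Let $V_\pm$ and $V_0$ be the Hermitian matrices belonging to $\cZ_\pm$ and to $N^3$ copies of $\cD$. Let $L_\pm$ be the Hermitian double of $C^{\otimes(a+3)}\otimes F_\pm$. Let $L_\pm$, $V_+$, $V_-$ and $V_0$ act on four separate tensor factors, sharing only the variable $y$. Matrices on different factors then commute. Put
\[
S_\pm=\gamma_1\otimes L_\pm+\gamma_2\otimes V_\pm,\qquad S_0=\gamma_3\otimes V_0 .
\]
At $\tau\ne0$, \eqref{eq:top} gives $S_\pm^2=WN\mu^2I$ and $S_0^2=WN^3I$. Moreover, $S_0$ anticommutes with $S_\pm$.

Twist all three arrays once, using the $8\times8$ sign pattern of $\gamma_1+\gamma_2+\gamma_3$, with new variable $x\in Y$. At the frequency $(0,0)$ we get $\tilde S_0=0$ and $\tilde S_\pm=\pm N\mu K$, where $K$ is a $G$-matrix with $K^*K=WI$.

\emph{Step 4.} Let $U_1,U_2$ be the pair given by Step 2 for $N^2$ copies and $\mu^2$ copies of $\cD$, in the variable $x$. Let $J_x,J_y$ be the constant functions one. Extend all matrices by identity factors to a common index set, and put
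\begin{align*}
M_1&=\begin{pmatrix}K\otimes J_x\otimes J_y&\tilde S_0\\ \tilde S_0&K\otimes J_x\otimes J_y\end{pmatrix}\otimes I_2+U_1\otimes J_y\otimes E,\\
M_2&=\begin{pmatrix}0&\tilde S_+\\ \tilde S_-&0\end{pmatrix}\otimes I_2+U_2\otimes J_y\otimes E .
\end{align*}
These are $G$-matrices. At $\tau\ne0$ only the twists contribute. At $\tau=0$, $\xi\ne0$, only the $U_i$ contribute. At $(0,0)$ the two matrices are $N^2\sm{K&0\\0&K}\otimes I_2$ and $N\mu\sm{0&K\\-K&0}\otimes I_2$. In all three cases,
\[
M_1^*M_1=WN^4I,\qquad M_2^*M_2=WN^2\mu^2I,\qquad M_1^*M_2=-M_2^*M_1 .
\]
Let $H_i$ be the Hermitian double of $M_i$, and take $X_1=M_1\otimes H_2\otimes I$ and $X_2=M_2\otimes I\otimes H_1$.
\end{proof}

\begin{corollary}\label{cor:sparse}
Let $S$ be a signed array, possibly rectangular, with $k$ minus signs and $S^*S=I\otimes\Theta$. Then there is an unsigned array over the same blocks with Gram matrix $w^kI\otimes\Theta$. Both dimensions are multiplied by the $k$th power of the order of $X_1$, and the relative frequencies of the nonzero blocks, up to $G$-multiples, are unchanged.
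\end{corollary}

\begin{proof}
Delete the minus sign at $(u,v)$. Tensor the other blocks of row $u$ and of column $v$ with $X_2$. Tensor all remaining blocks, including that at $(u,v)$, with $X_1$. Since $X_2X_1^{-1}X_2=-X_1$, the result arises from $S\otimes I$ as follows. Multiply row $u$ on the left by the unitary $X_2X_1^{-1}$, column $v$ on the right by $X_2$, and the other columns on the right by $X_1$. Repeat this for each minus sign.
\end{proof}

\subsection{Perfect families of bounded size}\label{ss:fam}

Full functions $u_1,\dots,u_T$ on an abelian group $\bA$ form a \emph{perfect family} if $\sum u_iu_i^*=T|\bA|\delta$. We use the same term for functions on a box $\bA\subset\Z^J$, extended by zero. The identity then persists on any quotient of $\Z^J$ into which the box injects. Tensor products and repetitions of perfect families are perfect, and so is the list of all full functions.

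Let $\Sigma$ be a finite set of primes containing $2$ and the prime divisors of $s$. A \emph{$\Sigma$-number} is a product of primes in $\Sigma$. From now on, $r$ is the number of prime factors of $s$, counted with multiplicity.

\begin{lemma}\label{lem:fam}
There is an integer $Q$, divisible by any prescribed $\Sigma$-number, such that the box $[Qd]^J$ carries a perfect family of size $(Qd)^r$ for every $\Sigma$-number $d$ and every $J\ge0$.
\end{lemma}

\begin{proof}
First work over the group $G_p$ of a prime order $p$ dividing $s$. We claim that for each $p'\in\Sigma$ the groups $\F_{p'}^j$ have perfect families whose size is bounded in $j$. A direct factor of bounded order can always be handled by the list of all functions. If $p'=p$, use the single perfect function $\zeta^{xy}$ on $\F_p^2$, where $\zeta$ generates $G_p$.

If $p'\ne p$, let $P\equiv1\pmod p$ be a power of $p'$, and let $\vartheta$ be a multiplicative character of $\F_P$ of order $p$. Thus $\vartheta\vartheta^*=P\delta-\one$, where $\one$ is the constant function. For each $g\in G_p$, define full functions on $\F_P^j$ by
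\[
X_0=1,\quad Y_0=g,\qquad X_{j+1}=\one\otimes Y_j,\quad Y_{j+1}=\delta\otimes X_j+\vartheta\otimes Y_j .
\]
By induction,
\[
\sum_gX_jY_j^*=0,\qquad \sum_g\big(X_jX_j^*+P\,Y_jY_j^*\big)=p(P+1)P^j\delta .
\]
This proves the claim.

Consequently there is one $T$ such that, for each $p\mid s$ and each $\Sigma$-number $d$, some group of order $d$ has a perfect family of size $T$ over $G_p$. Substitute it into the array $\Gamma$ of order $n$. For $p=2$ this gives a Hadamard matrix of order $nd$. For odd $p$, take a large field $F_p'$ of characteristic $p$, independent of $d$. Replace the sign $\eta(\alpha_u-\beta_v)$ in position $(u,v)$ by the convolution matrix of
\[
x\longmapsto\zeta^{\operatorname{Tr}(x^2/(\alpha_u-\beta_v))}
\]
on that field. By \eqref{eq:gauss}, this gives a generalized Hadamard matrix over $G_p$ of order $nd|F_p'|$. Let $Q$ be $n\prod_{p\text{ odd}}|F'_p|$ times the prescribed number. Then every $G_p$ has a generalized Hadamard matrix of order $Qd$, for every $\Sigma$-number $d$.

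Choose subgroups $1=G^0<\dots<G^r=G$ with prime indices. Let $K_i$ be a matrix over $G^i$ of order $Qd$ whose image over $G^i/G^{i-1}$ is generalized Hadamard. For each $(z_{1-r},\dots,z_0)\in[Qd]^r$ define
\[
u(z_1,\dots,z_J)=\prod_{j=1}^J\prod_{i=1}^rK_i(z_{j-r-1+i},z_j).
\]
Consider the total autocorrelation at a nonzero shift. Let $j$ be the first shifted coordinate, and let $i$ be least such that $\chi$ is nontrivial on $G^i$. The factors $K_{i'}$ with $i'<i$ disappear under $\chi$, and factors with no shifted argument cancel. The variable $z_{j-r-1+i}$ then occurs only in the inner product of two distinct columns of $\chi(K_i)$. Summing over this variable gives zero.
\end{proof}

Let $\cN$ be the multiplicative semigroup with identity generated by $Q$ and $\Sigma$. Take products of the boxes $[Q]^J$ and $[Qp']^{J_{p'}}$, for $p'\in\Sigma$. This gives one $T_0\in\cN$ with the following property.
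\begin{equation}\label{eq:boxes}
\parbox{0.85\textwidth}{For every $d\in\cN$ and all large $j$, some box with $dQ^j$ points carries a perfect family of size $T_0$.}
\end{equation}

\subsection{Generalized Hadamard matrices}\label{ss:gh}

\begin{proposition}\label{prop:gh}
Every integer $N_0\ge1$ has a multiple $Q$ with the following property. For each $k\ge0$ there is a multiple $t_0$ of $Q$ such that $G$ has a generalized Hadamard matrix of order $t_0^2(Qs^k)^{2J}$ for every $J\ge0$.
\end{proposition}

We first fix some lists that depend only on $G$. If $F$ is a uniformly random arrangement on $\Z_L$ of $L$ given elements of $G$ with sum $\sigma$, then
\begin{equation}\label{eq:arr}
\mathrm E\,\hat F(\lambda)=0,\qquad \mathrm E\,|\hat F(\lambda)|^2=\frac{L^2-|\sigma|^2}{L-1}\qquad(\lambda\ne0).
\end{equation}
A list of full functions \emph{covers} a set of frequencies if its energy is zero off that set and is a positive constant, independent of $\chi$, on it. The constant is a rational algebraic integer in all cases below, and hence an integer.

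On $\bE_0=\Z_{s(s-1)}$, the value counts $(2s-2,s-2,\dots,s-2)$ and $(0,s,\dots,s)$ give the sums $s$ and $-s$. For their arrangements, the mean energy in \eqref{eq:arr} is at most $s^2$. By repeating these arrangements and adding balanced ones, we obtain lists $\cF_+$ and $\cF_-$ of equal length. Both have the same energy $e$ at every frequency, including zero, and corresponding members have opposite real sums. We may assume that a list $\cF_0$ of balanced functions covers the nonzero frequencies with the same energy $e$.

On $\bB_0=G\times\Z_L$ with $L=s(s-2)$, let $\varphi(g,l)=g$. Divide the frequencies into three classes: the trivial one, that of $\varphi$, and the rest. The first two classes are covered by the functions $1$ and $\varphi$.

For the third class, let $F(1,\cdot)=1$. For $g\ne1$, let $F(g,\cdot)$ be an independent random arrangement of $s$ copies of $G\setminus\{1,g\}$. The sum of $F(g,\cdot)$ is $s^2[g=1]-s(1+g)$. So at $\lambda=0$ the energy is $s^4$ on the third class and zero on the first two. At $\lambda\ne0$, by \eqref{eq:arr}, the mean energy is $sL(L-s)/(L-1)<s^4$. Mixing in functions for which all $F(g,\cdot)$ are independent balanced arrangements gives a list that covers the third class.

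Now choose $\Sigma$ to contain $2$, $\ell$, and the prime divisors of $s$, $N_0$, $|\bB_0|$, $|\bE_0|$, $w$, the order of $X_1$, and the energies of these lists. Take $Q$ from Lemma \ref{lem:fam}, divisible by $N_0$.

\begin{lemma}\label{lem:comp}
For each $T\in\cN$ there are $L,m\in\cN$ and an $m\times m$ pattern of signs and zeros, with zero diagonal, having the following property. Let $\bA_0$ be an abelian group with a perfect family of size $T$, and put $t=L|\bA_0|$. Then there are orthogonal full vectors $\xi_1,\dots,\xi_b$ of length $t$, and a signed array $S$ with that pattern over full $t\times t$ matrices, such that
\[
S^*S=SS^*=mt\,I\otimes\Pi,\qquad \Pi=I-t^{-1}\sum_i\xi_i\xi_i^* .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the vectors.} Substitute the family into $\Gamma$ and write the result as $(\epsilon_{ij}u_{ij})_{i,j\in\Z_n}$. Change the signs of rows so that $\epsilon_{i0}=1$. On $\bA=\bA_0\times\Z_n$ put $f^0_{ij}=u_{ij}\otimes\delta_i$ and $f^1_{ij}=(f^0_{ij})^*$. For fixed $j$ and $c\in\{0,1\}$, the supports of the $f^c_{ij}$ partition $\bA$, and
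\begin{equation}\label{eq:f}
\sum_i\epsilon_{ij}\epsilon_{ij'}(f^c_{ij})^*f^c_{ij'}=[j=j']\,|\bA|\,\delta .
\end{equation}
The blocks will act on $\bB\times\bE\times\bA$, where $\bB=\bB_0^{4n}$ and $\bE=\bE_0^n$. Thus $L=n|\bB||\bE|$.

Applying $\varphi$ to the $4n$ coordinates of $\bB$ gives orthogonal full vectors, which we name $\varphi_i^c$ and $\omega_i^c$. Let $U_i$ be the space of functions on $\bE$ that depend only on coordinate $i$ and have sum zero. By \eqref{eq:f}, the columns of the matrices
\[
\Xi_j^c=\sum_i\epsilon_{ij}\,\varphi_i^c\otimes\one_{\bE}\otimes f_{ij}^c
\]
form an orthogonal basis of $\operatorname{span}\{\varphi_i^c\}\otimes\one_{\bE}\otimes\mathbb C^{\bA}$. The columns of $\Xi_0^0$ and $\Xi_0^1$ are full and have no signs. These are the vectors $\xi_i$.

\emph{Step 2: the other $\Xi_j^c$.} Fix $j\ne0$ and $c$. For $i\in\Z_n$ put
\[
Y_i=\Lambda\big(f^c_{i,j}V^{(0)},\ f^c_{i+1,j}V^{(1)},\ \dots,\ f^c_{i+n-1,j}V^{(n-1)}\big).
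\]
Here $V^{(0)}=\Lambda(\cF_{\epsilon_{ij}})$ and $V^{(k)}=\Lambda(\cF_0)$ for $k\ne0$. The $V^{(k)}$ act on separate tensor factors and share only the variable in $\bE_0$.

Each nonzero entry of $Y_i$ has the form $\pm F\otimes f^{c'}_{i+k,j}$, with $F$ full on $\bE_0$. The positions of these entries, their signs, and the values of $k$ and $c'$ do not depend on $i$. At a nonzero frequency of $\bE_0$ we have $Y_i^2=e|\bA|I$. At the zero frequency only the term $k=0$ survives, and
\[
Y_i(u,v)=\epsilon_{ij}\,f_{ij}^{c(u)}\,Y'(u,v).
\]
The matrix $Y'$ is real, symmetric and independent of $i$, with $Y'^2=eI$. The exponent $c(u)$ is $c$ or $1-c$, according to the first Jordan--Wigner bit of $u$.

Regard the entries of $Y_i$ as functions on $\bE\times\bA$ through coordinate $i+j$ of $\bE$, and define
\[
S_{j,c}(u,v)=\sum_i\varphi_i^{c(u)}(\omega_j^c)^*\otimes Y_i(u,v).
\]
Because the supports partition $\bA$, every block is zero or a signed full matrix. By the two formulas for $Y_i$, the array $S_{j,c}$ is a multiple of a partial isometry, with squared singular value $|\bB|^2|\bE_0|^{2n-2}e|\bA|$. Its initial space in each block column and its final space in block row $u$ are
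\[
\omega_j^c\otimes\Big(\mathbb C\one_{\bE}\oplus\bigoplus_iU_i\Big)\otimes\mathbb C^{\bA}
\quad\text{and}\quad
\operatorname{ran}\Xi_j^{c(u)}\oplus\bigoplus_i\varphi_i^{c(u)}\otimes U_{i+j}\otimes\mathbb C^{\bA}.
\]
For each $u$, these spaces are mutually orthogonal as $(j,c)$ varies, and their sum does not depend on $u$.

\emph{Step 3: the remaining space.} An \emph{atom} is a tensor product of $\mathbb C^{\bA}$, one of the three frequency classes in each factor $\bB_0$, and the zero or the nonzero frequencies in each factor $\bE_0$. Together with the $\xi_i$, the spaces in Step 2 add up to a sum of atoms.

Each remaining atom is covered by a product of our fixed lists, the perfect family on $\bA_0$, and the list of all full functions on $\Z_n$. Apply $\Lambda$ to each such product list. Collect these arrays together with all $S_{j,c}$ and $S_{j,c}^*$. Their orders are powers of two, and their squared singular values lie in $\cN|\bA_0|$.

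Tensor them with sums of $\gamma$'s and with identity matrices, treating all $S_{j,c}$ alike. We can make the orders equal and make all the squared singular values equal to $\kappa t$, for some $\kappa\in\cN$. Then tensor them with distinct powers of a cyclic shift whose order is a large power of two, and add. The supports are disjoint, and both the initial spaces and the final spaces are orthogonal. So the sum $S_0$ is a signed array with
\[
S_0^*S_0=S_0S_0^*=\kappa t\,I\otimes\Pi .
\]
Its order $n_0\ge\kappa$ is a power of two, and its pattern depends only on $T$.

Taking traces shows that $S_0$ has fewer than $n_0\kappa$ nonzero blocks. Number $n_0\kappa$ cells, including these, and apply Lemma \ref{lem:spread}. By Lemma \ref{lem:full}, we can use a real Hadamard matrix of order $h\in\cN$. The result has order $m=h^2\kappa$ and the required Gram matrices. All its rows and columns have the same positive number of zero blocks. By K\"onig's theorem, we may permute the columns so that the diagonal is zero.
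\end{proof}

Corollary \ref{cor:sparse} increases the order faster than the Gram matrix. The next lemma increases them by the same factor.

\begin{lemma}\label{lem:dense}
For each $m\times m$ pattern of signs and zeros with zero diagonal, where $m\in\cN$, there is $d\in\cN$ with the following property. If a signed array $S$ over square $G$-matrices has this pattern and $S^*S=I\otimes\Theta$, then some unsigned array over the same blocks has order $md$ and Gram matrix $dI\otimes\Theta$.
\end{lemma}

\begin{proof}
Let $\Gamma$, of order $n$, be the array for $T_0$ variables. For the pattern of $S\otimes\Gamma$, Corollary \ref{cor:sparse} multiplies the order by some $a\in\cN$ and the Gram matrix by some $w_0\in\cN$. By \eqref{eq:boxes}, there are perfect families $u'$ and $u$ on boxes with $v'=maQ^j$ and $v=w_0v'$ points. Regard $u$ as a family on a group of order $v$, and embed the box of $u'$ in a group whose order $c$ is a power of $\ell$.

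Removing the signs from $S\otimes\Gamma(u')$ gives an unsigned array $K$ over the blocks of $S$. It has order $mnac$ and Gram matrix $nvI\otimes\Theta$.

Take a large $q$ as in Section \ref{ss:signs}, divisible by $c$, and twist $S\otimes\Gamma(u)\otimes\theta$ over $\F_q$. The twist has order $mnvq^2$ over the blocks of $S$. By \eqref{eq:twist}, its Gram matrix is $nvq^2I\otimes\Theta$ at $\tau\ne0$, and it vanishes at $\tau=0$.

Each diagonal zero of $S$ has become a zero square indexed by $nvq$ points and the variable $y$. Since $mnac$ divides $nvq$, we can fill it with $(K\oplus\dots\oplus K)\otimes J_y$. This changes nothing at $\tau\ne0$, and it supplies the Gram matrix $nvq^2I\otimes\Theta$ at $\tau=0$. Take $d=nvq^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gh}]
Put $T=T_0(Qs^k)^r$. Take $L$, $m$ and the pattern of $S$ from Lemma \ref{lem:comp}, and let $\Gamma$, of order $n$, be the array for $T$ variables. Let $d$ be given by Lemma \ref{lem:dense} for the pattern of $S\otimes\Gamma$.

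By \eqref{eq:boxes}, for a fixed large $j$ there are groups of orders $mndQ^j$ and $LQ^j$ with perfect families of size $T_0$. Multiply both by $\Z_{Qs^k}^J$. This gives groups $\bA_0$ and $\bA'$ with perfect families of size $T$, and
\[
t=L|\bA_0|=mnd|\bA'|=t_0(Qs^k)^J,\qquad t_0=LmndQ^j .
\]
Build $S$ from $\bA_0$, substitute the family on $\bA'$ into $\Gamma$, and apply Lemma \ref{lem:dense} to $S\otimes\Gamma$. The result is an unsigned $t\times t$ array $U$ over the blocks of $S$, with $U^*U=t^2I\otimes\Pi$. Every block $B$ satisfies $B=\Pi B\Pi$, so $UU^*=U^*U$ as well.

The traces of the diagonal blocks of these two products show that each block row and each block column of $U$ has exactly $b$ zeros. By K\"onig's theorem, the zero positions split into permutation matrices $P_1,\dots,P_b$. The matrix
\[
H=U+\sum_iP_i\otimes\xi_i\xi_i^*
\]
is full, has order $t^2$, and satisfies $H^*H=t^2I\otimes\Pi+t^2I\otimes(I-\Pi)=t^2I$.
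\end{proof}

\subsection{The results of Sections 3 and 4}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
A scheme $D$ as in (ii) satisfies $DD^*\le h|Y|I$. Adding the $h$ diagonal blocks of this inequality gives (i).

Assume (i). The ring $\cR=\mathbb Q[G]/(\sum_gg)$ is a product of cyclotomic fields, and its complex homomorphisms are the characters $\chi$. The matrix $\Theta=|Y|^{-1}\sum w_iu_iu_i^*$ has entries in $\cR$, satisfies $0\le\Theta\le I$, and has trace $\sum w_i$.

\emph{Step 1.} We show that $\Theta$ is a rational convex combination of orthogonal projections over $\cR$, each having the same rank for all $\chi$.

Let $\mathcal K$ be the set of Hermitian matrices $\Theta'$ over $\cR\otimes\R$ that satisfy $0\le\Theta'\le I$, have the same trace for all $\chi$, and agree with $\Theta$ on $\ker\Theta$ and on $\ker(I-\Theta)$. Then $\Theta$ lies in the relative interior of $\mathcal K$.

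A point of a unit cube with coordinate sum $\sigma$ is an average of vertices with sums $\lfloor\sigma\rfloor$ and $\lfloor\sigma\rfloor+1$, in proportions determined by $\sigma$. Applying this to the eigenvalues shows that $\mathcal K$ is the convex hull of the projections it contains. Those with entries in $\cR$ are dense among them, because both kernels are defined over $\cR$ and a basis can be approximated over $\cR$. So $\Theta$ is a convex combination of such projections. All these points lie in a rational vector space, so the coefficients can be taken rational.

\emph{Step 2.} For each of these projections, choose an orthogonal basis $e_1,\dots,e_\rho$ of its range over $\cR$. A totally positive element of a totally real field is a sum of four squares \cite{Sie}. So we can write $(e_j^*e_j)^{-1}=\sum_{l=1}^4x_{jl}^2$ with $x_{jl}=x_{jl}^*\in\cR$.

Place the arrays $\Lambda(x_{j1},\dots,x_{j4})\otimes e_j$ side by side. This gives a $16\times16\rho$ array with entries in $\cR^Y$ and orthonormal columns. The sum of $vv^*$ over its entries $v$ is $16$ times the projection. Take a direct sum of these arrays in the proportions of Step 1, and then the direct sum of all its multiples by elements of $G$.

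The resulting $n\times n'$ array $P$ has $P^*P=I$ and $n'/n=\sum w_i$, and the sum of $vv^*$ over its entries is $n\Theta$. By orthogonality of characters, the rational tensor $\sum_g(gv)\otimes(gv)$ is a linear function of $vv^*$. Hence Lemma \ref{lem:exchange} applies to the list in which each $gu_i$ has multiplicity proportional to $w_i$. We obtain a signed array over the $u_i$ with scalar Gram matrix, the same ratio $n'/n$, and the required relative frequencies.

\emph{Step 3.} Remove the signs by Corollary \ref{cor:sparse}. Since the Gram matrix is scalar, all columns have the same number $\kappa$ of nonzero entries. Number the nonzero cells and apply Lemma \ref{lem:spread}, using a generalized Hadamard matrix of sufficiently divisible order $h_0$ from Proposition \ref{prop:gh}. The result is a scheme as in (ii), with $h=h_0^2\kappa$. For $s=2$ the signs already belong to $G$, and Lemma \ref{lem:full} supplies the Hadamard matrix.

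For several systems, equalize the values of $\kappa$ by tensoring with sums of $\gamma$'s before the signs are removed, and with copies of $X_1$ afterwards. Then use the same $h_0$.
\end{proof}

In the remaining proofs, vectors that are $G$-multiples of one another are merged and their weights are added.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:crit} to two systems. The first has $|Y|=1$ and weight one, and gives $H$. The second consists of all permutations of $Y=G$, with equal weights of total $s-1$. For it, $\sum w_iu_iu_i^*=sI-\one\one^T\le sI$, and it gives $L$.

On each slice, the variables $a_p,a_{p'},b_q,b_{q'}$ are independent and uniform when $p\ne p'$ and $q\ne q'$. So the main effect spaces of the $a_p$ and the $b_q$, and the interaction spaces of the pairs $(a_p,b_q)$, are orthogonal to one another and to the constants. On each slice, the image under $\chi$ of a column in \eqref{eq:design} lies in the corresponding space.

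It remains to compare two columns that belong to the same space. If $\chi\ne\chi'$, their inner product vanishes on averaging over $a_p$, or over $b_q$ for columns of the third kind. If $\chi=\chi'$, it is a multiple of the inner product of two distinct columns of $\chi(L)$ or $\chi(H)$, which is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rao}]
Sylvester matrices settle $s=2$, so let $s\ge3$. For a list of full vectors on a set $X$ with positive rational weights, put
\[
\Theta_\chi=|X|^{-1}\sum_iw_i\,\chi(u_i)\chi(u_i)^*.
\]
Call a subspace $\mathcal E\subset\R^X$ \emph{framed} if, for some list, every $\Theta_\chi$ is the projection onto $\mathcal E$. Call it \emph{split} if, for some list, the $\Theta_\chi$ are mutually orthogonal projections whose sum is the projection onto $\mathcal E$.

Both properties are preserved by orthogonal sums. Framed spaces are closed under tensor products, and a split space tensored with a framed space is split. The constants and $\R^X$ are framed, and so is $\one_n^\perp$ when $s\mid n$. The identity function of $G$ splits $\one_s^\perp$, and hence every $\one_{s^j}^\perp$ is split.

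If $\mathcal E$ is split and orthogonal to the constants, Theorem \ref{thm:crit} gives an orthogonal array on $[h]\times X$ with $h\dim\mathcal E/(s-1)$ columns, whose contrasts lie in $\R^h\otimes\mathcal E$.

\emph{Step 1.} Let $b$ be the column of the $s-1$ nonidentity elements of $G$, and put
\[
M=(\gamma_1+\dots+\gamma_{s-1})\otimes b+\gamma_s\otimes\one_{s-1}.
\]
This matrix has $K=(s-1)2^s$ rows and $2^s$ columns, and every row has $s$ nonzero entries. Summed over $\chi$, the matrices $bb^*$, $b\one^*$ and $\one\one^*$ become $sI-\one\one^T$, $-\one\one^T$ and $(s-1)\one\one^T$. Hence
\[
\sum_\chi\chi(M)\chi(M)^*=s(s-1)I .
\]
So the columns of all the $\chi(M)$ together form an orthogonal basis of $\mathbb C^K$, with equal lengths.

\emph{Step 2.} Call $Z$ \emph{good} if $\R^K\otimes\one_Z^\perp$ is split. The number $s$ is good. Products of good numbers are good, because
\[
\one_{ZZ'}^\perp=(\one_Z^\perp\otimes\one)\oplus(\R^Z\otimes\one_{Z'}^\perp).
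\]
We claim that for each multiple $Q$ of $s^2$, some $Qs^k$ is good.

Let $\mathcal P$ be the set of balanced functions $\rho:[Q]\to G$, and let $V_\rho$ be the contrast space of $\rho$. Let $L$ be a large power of $s$, and take $X=[K]\times[Q]\times[L]^{\mathcal P}$. Let $U_\rho$ consist of the functions of the coordinate $y_\rho$ that have sum zero.

The complement $V_\rho^\perp$ in $\R^Q$ is framed, being the sum of the constants and a copy of $\R^s\otimes\one^\perp_{Q/s}$. So the spaces $\R^K\otimes V_\rho^\perp\otimes U_\rho$ are split. So are the spaces $\R^K\otimes\R^Q\otimes\bigotimes_{\rho\in\mathcal I}U_\rho$ with $|\mathcal I|\ge2$. It remains to split
\begin{equation}\label{eq:rest}
(\R^K\otimes\one_Q^\perp\otimes\one)\ \oplus\ \bigoplus_\rho\R^K\otimes V_\rho\otimes U_\rho .
\end{equation}

Choose $\rho$ and a column $c$ of $M$ uniformly at random. For each $i\in[K]$, independently, let $F_i$ be a random arrangement of $L$ elements of $G$ with sum $(L/s)M_{ic}$. Such elements exist because $s^2\mid L$. Put $u(i,x,y)=\rho(x)F_i(y_\rho)$. By \eqref{eq:arr},
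\[
\mathrm E\,\chi(u)\chi(u)^*/|X|=\alpha\Pi_\chi+\beta\Pi'_\chi .
\]
Here $\Pi_\chi$ projects onto $\operatorname{ran}\chi(M)\otimes\one_Q^\perp\otimes\one$, and $\Pi'_\chi$ projects onto $\bigoplus_\rho\mathbb C^K\otimes\chi(\rho)\otimes U_\rho$. The positive rational numbers $\alpha,\beta$ do not depend on $\chi$. Moreover, $\alpha$ does not depend on $L$, and $\beta=O(1/L)$.

The same construction with $M$ replaced by zero gives a positive multiple of $\Pi'_\chi$. So for large $L$ a weighted combination gives $\Theta_\chi=\Pi_\chi+\Pi'_\chi$. By Step 1, this splits \eqref{eq:rest}, and the claim follows.

\emph{Step 3.} Take $Q$ from Proposition \ref{prop:gh} with $N_0=s^2$, and choose $k\ge1$ such that $Qs^{k-1}$ is good. For the resulting $t_0$, choose $k'$ such that $t_0^2s^{k'}$ is good. If $2J\ge k'$, then
\[
Z=t_0^2(Qs^k)^{2J}=(t_0^2s^{k'})\,(Qs^{k-1})^{2J}\,s^{2J-k'}
\]
is both good and the order of a generalized Hadamard matrix $H$.

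Since $Z$ is good, for some $h$ there is an orthogonal array on $[h]\times[Z]$ with $h(Z-1)/(s-1)$ columns $d_c$, each balanced on every slice. For runs $(x,z_1,\dots,z_j)\in[h]\times[Z]^j$, take the columns
\[
d_c(x,z_i)\,H^{\otimes(i-1)}\big((z_1,\dots,z_{i-1}),c'\big),\qquad i\in[j],\quad c'\in[Z]^{i-1}.
\]
Columns with different $i$ are orthogonal, by summing over the later coordinate. For equal $i$, the first factor gives orthogonality unless both $c$ and the characters agree, and in that case the second factor gives it. The number of columns is $h(Z^j-1)/(s-1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shr}]
Here $4\mid n$ and $n=1+(s-1)m$, so $m$ is odd and $ms\equiv2\pmod4$. The indicators of the levels of one column span its contrast space together with the constants. Hence, as rational quadratic forms,
\[
ms\langle n/s\rangle\cong n\langle1\rangle\perp(m-1)\langle n\rangle .
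\]
Scale by $n$, and use $4\langle a\rangle\cong4\langle1\rangle$ for $a>0$ together with Witt cancellation. This gives $\langle s,s\rangle\cong\langle1,1\rangle$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sdp}]
In an array built from $\cF$, let $f$ occur in $h^2w_f$ pairs of a slice and a column. Then $\sum w_f=m/h$. The projections onto the contrast spaces of the columns have sum at most $I$. Adding the diagonal blocks gives $\sum w_f\Pi_f\le I$.

Conversely, take rational feasible weights. These approximate the maximum, because weights may be rounded down. Fix $j$. For each $i\in[j]$, consider the functions $\phi(z_1,\dots,z_{i-1})f'(x)$ on $G^{i-1}\times X$, where $\phi$ is any full function and $f'$ is any labelling of $f$ by $G$. Give those belonging to $f$ equal weights with total $(s-1)s^{i-1}w_f$. The corresponding matrix $\Theta$ is $I\otimes\sum w_f\Pi_f\le I$.

Theorem \ref{thm:crit} gives $j$ difference schemes with a common $h$. Regard them as functions on $[h]\times G^j\times X$, and multiply the columns of the $i$th scheme by $z_i$. Summation over the latest coordinate $z_i$ involved gives orthogonality when the values of $i$ or the characters differ. The difference scheme property covers the remaining case. The array is built from $\cF$, has $hs^j$ slices, and has $h(s^j-1)\sum w_f$ columns. Now let $j\to\infty$.
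\end{proof}

\end{document}
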